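\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\UU}{\mathsf{U}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pcl}{\pi_{\mathrm{cl}}}
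\newcommand{\eps}{\varepsilon}

\title[Quantizations of Typical Symplectic Maps]{Quantizations of Typical Symplectic Maps: Strong Convergence and Spectral Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that after an arbitrarily small random Hamiltonian perturbation, chosen once and for all values of Planck's constant, any tuple of at least two quantized maps of a closed K\"ahler manifold almost surely converges strongly to the regular representation of the free group. The tuple is also a quantum expander, whose spectral gap converges to the classical one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main result}
This paper determines the limiting norm of every polynomial in a typical tuple of quantized maps. Let $(M,\omega)$ be a closed connected K\"ahler manifold of complex dimension $d\ge 1$, and let $L\to M$ be a Hermitian holomorphic line bundle of curvature $-i\omega$. The quantum states at Planck constant $1/k$ form the finite dimensional space $H_k$ of holomorphic sections of $L^k$. A function $h$ is quantized by the Toeplitz operator $T_k(h)$, which multiplies by $h$ and projects back to $H_k$. By a \emph{quantized map} we mean a symplectomorphism $f$ of $M$ together with unitaries $U_k$ of $H_k$ such that, for some $C$ and $r$,
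\begin{equation}\label{eq:egorov}
\|U_k^*T_k(h)U_k-T_k(h\circ f)\|\le Ck^{-1}\|h\|_{C^r}\qquad\text{for all $k$ and all } h\in C^\infty(M).
\end{equation}
For instance, a smooth Hamiltonian $V=(V_s)_{0\le s\le 1}$ gives a quantized map $(\phi_V,U_k(V))$. Here $\phi_V$ is the time one map, and $U_k(V)$ is the time one solution of $\dot U=-ikT_k(V_s)U$, $U(0)=1$.

Fix $m\ge2$ arbitrary quantized maps $(f_i^0,U^0_{i,k})$ and a number $\kappa\in(0,1]$. In \S\ref{ss:noise} we write down a random smooth Hamiltonian, whose law depends only on $M$ and $\kappa$, and each of whose $C^s$ norms is $O(\kappa)$. We take independent copies $V^1,\dots,V^m$ of it and set
\[
f_i=\phi_{V^i}\circ f_i^0,\qquad U_{i,k}=U_k(V^i)\,U^0_{i,k}.
\]
The same sample is used for every $k$.

These data define three unitary representations of the free group $\F_m$. The first, $\pi_k$, acts on $H_k$ and sends the $i$th generator to $U_{i,k}$. The second, $\Ad\pi_k$, acts by conjugation on $\End(H_k)$ with the Hilbert--Schmidt norm. The third, $\pcl$, acts on $L^2(M)$ by $h\mapsto h\circ f_i^{-1}$. A subscript $0$ will denote the traceless operators or the functions of mean zero. We write $\lambda$ for the regular representation on $\ell^2(\F_m)$.

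\begin{thm}\label{thm:main}
(Strong Convergence) Almost surely, for every $q\in\C[\F_m]$,
\begin{align}
\lim_{k\to\infty}\|\pi_k(q)\|&=\|\lambda(q)\|,\label{eq:main1}\\
\lim_{k\to\infty}\big\|\Ad\pi_k(q)|_{\End_0(H_k)}\big\|&=\big\|\pcl(q)|_{L^2_0(M)}\big\|.\label{eq:main2}
\end{align}
\end{thm}

The most important polynomial is the average $q_0$ of the $2m$ generators and inverse generators. By Kesten's theorem \cite{Kes}, $\|\lambda(q_0)\|=\rho_m:=\sqrt{2m-1}/m$. The operator $\Phi_k=\Ad\pi_k(q_0)$ is the quantum channel
\[
\Phi_k(A)=\frac1{2m}\sum_{i=1}^m\big(U_{i,k}AU_{i,k}^*+U_{i,k}^*AU_{i,k}\big).
\]

\begin{cor}\label{cor:expander}
(Quantum Expansion) Almost surely, $\|\pi_k(q_0)\|\to\rho_m$ and
\[
\lim_{k\to\infty}\big\|\Phi_k|_{\End_0(H_k)}\big\|=\big\|\pcl(q_0)|_{L^2_0(M)}\big\|<1.
\]
Moreover, for each $\eta>0$ the number of eigenvalues of $\Phi_k$ of modulus greater than $\rho_m+\eta$ is bounded independently of $k$.
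\end{cor}

\subsection{Examples}
No chaoticity is required of the unperturbed maps. They may all be the identity.

\begin{example}
Let $M=\C P^1$ and $L=\mc O(1)$, so that $H_k$ is the irreducible representation of $\SU(2)$ of dimension $k+1$. Every element of $\SU(2)$ gives a quantized map, with no error in \eqref{eq:egorov}. Hence any pair of rotations has arbitrarily small smooth Hamiltonian perturbations for which $\|U_{1,k}+U_{1,k}^*+U_{2,k}+U_{2,k}^*\|\to2\sqrt3$. The same holds for any pair of kicked tops.
\end{example}

\begin{example}
On the torus, the matrices $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\2&1\end{smallmatrix}\right)$ act with a spectral gap on $L^2_0$. Their metaplectic quantizations commute with the parity operator, so their channel fixes a nonzero traceless matrix for every $k\ge3$. Thus a classical gap does not by itself give a quantum gap, and \eqref{eq:main2} is false without the perturbation.
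\end{example}

\subsection{Relationship with other works}
Strong convergence was discovered by Haagerup and Thorbj\o rnsen \cite{HT}. It was proved for Haar unitaries by Collins and Male \cite{CM}, and for random permutations by Bordenave and Collins \cite{BC19}. Hastings \cite{Has} showed that Haar unitaries are optimal quantum expanders. Strong convergence in tensor representations is due to Bordenave and Collins \cite{BC24}, and Magee and de la Salle \cite{MdlS} extended it to representations of very large dimension.

In all of these theorems the generators are sampled from groups that grow with the dimension. It is a well known problem to obtain strong convergence from generators sampled once from a fixed group; see the survey \cite{vH}. The model case is $\SU(2)$, where Gamburd, Jakobson and Sarnak \cite{GJS} asked whether almost every tuple has a spectral gap. A gap is known for the arithmetic tuples of \cite{LPS}, where it is optimal, and for algebraic tuples generating a dense subgroup \cite{BG}. For random tuples a zero--one law is known \cite{Fis,PS}. Theorem \ref{thm:main} solves the semiclassical form of this problem, in which the fixed group consists of Hamiltonian flows and quantization takes the place of the irreducible representations. We do not settle the question for $\SU(2)$ itself, because our perturbations involve infinitely many parameters.

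For quantized maps subject to a noise that smooths at a fixed scale, Nonnenmacher \cite{Non} proved that the spectrum of the channel converges to the classical spectrum. A channel built from finitely many unitaries has no such smoothing. Egorov's theorem then describes only its action on slowly varying observables, which form a vanishing fraction of $\End(H_k)$. Gross and Eisert \cite{GE} transferred the gap of the Margulis expander to a quantum channel, using the exact Egorov theorem for affine maps. We are not aware of an earlier result like \eqref{eq:main2} for nonlinear maps. On the classical side, \cite{DD25,DDZ} obtain $L^2$ spectral gaps for random diffeomorphisms from hypotheses of expansion on average. The classical gap needed for Corollary \ref{cor:expander} will be derived from our main estimate.

The closest precedent for our method is in graph theory. Mohanty, O'Donnell and Paredes \cite{MOP} showed that random signs on a graph with $N$ vertices give a nearly optimal norm if no ball of radius about $(\log\log N)^2$ contains two cycles. O'Donnell and Wu \cite{OW} treated general polynomials. These papers use the trace method. For quantized maps that method would require following wave packets beyond the Ehrenfest time, and we argue differently.

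\section{Setting and basic definitions}

\subsection{Quantization}
We write $|h|_s$ for the $C^s$ norm, $\vol=\omega^d/d!$, and usually $T$ for $T_k$. Constants $C$ may depend on $M$, $L$, $\kappa$ and the unperturbed maps, but not on $k$, on the sample, or on the level $n$ introduced below. Fix an isometric embedding $\iota=(\iota_1,\dots,\iota_p)\colon M\to\R^p$ and put $\iota_0=1$. Distances and balls refer to $\dist(x,y)=|\iota(x)-\iota(y)|$.

The map $T$ is positive and $\|T(h)\|\le|h|_0$. We choose the sign of the Hamiltonian vector field $X_h$ so that \eqref{eq:comm} below holds. By \cite{BMS}, with the remainders given in \cite{CP},
\begin{align}
\|T(h)T(h')-T(hh')\|&\le Ck^{-1}|h|_2|h'|_2,\label{eq:prod}\\
\|ik[T(h),T(h')]-T(X_hh')\|&\le Ck^{-1}|h|_3|h'|_3.\label{eq:comm}
\end{align}
Differentiating along the flow and using \eqref{eq:comm} shows that $(\phi_V,U_k(V))$ satisfies \eqref{eq:egorov} with $r=3$, and with a constant depending only on a bound for $\int_0^1|V_s|_4\,ds$.

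Let $e_x\in H_k$ be the unit coherent state at $x$, let $B_k$ be the Bergman kernel on the diagonal, and let $\nu=B_k\vol$. Thus $|\langle u,e_x\rangle|^2=|u(x)|^2/B_k(x)$ for $u\in H_k$. We will use the following standard asymptotics; see \cite{MM,CP}. In \eqref{eq:second} the function $h$ is fixed and real, and in \eqref{eq:overlap} the number $R$ is fixed.
\begin{gather}
T(h)^2=T(h^2)-\tfrac1{2k}T(|\nabla h|^2)+O(k^{-2}),\label{eq:second}\\
B_k=(k/2\pi)^d(1+O(k^{-1})),\qquad \langle T(h)e_x,e_x\rangle=h(x)+O(k^{-1}|h|_2),\label{eq:bergman}\\
|\langle e_x,e_y\rangle|^2=e^{-k\dist(x,y)^2/2}+o(1)\quad\text{uniformly for }\dist(x,y)\le R/\sqrt k.\label{eq:overlap}
\end{gather}

\subsection{The random Hamiltonian}\label{ss:noise}
For $n\ge1$ put
\[
\ell_n=e^{-n},\qquad \eps_n=n^{-n},\qquad t_n=\lfloor(\log n)^2\rfloor.
\]
Let $\mc C_n$ be a maximal $\ell_n$-separated subset of $M$. We regard these as disjoint index sets. Fix a smooth $\psi\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. For $c\in\mc C_n$ and $0\le a\le p$ let
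\[
\varphi_{c,a}(x)=\psi(\dist(x,c)/\ell_n)\,\iota_a(x).
\]
Let the variables $\xi_{i,c,a}$ be independent and uniform on $[-1,1]$. A \emph{pulse of level $n$} is the time one map of one of the Hamiltonians $\kappa\eps_n\xi_{i,c,a}\varphi_{c,a}$, $c\in\mc C_n$, or its quantization. The \emph{kick} $(i,c)$ is the composition of these pulses for $a=0,\dots,p$. It is supported in $B(c,4\ell_n)$.

The Hamiltonian $V^i$ performs the kicks $(i,c)$ one after another, in a fixed order of nondecreasing level. The pulses of level $n$ share equally a time interval of length $2^{-n}$, and each is run with a smooth bump profile in time. As $\eps_n$ decays faster than any exponential, $V^i$ is smooth and its $C^s$ norms are $O(\kappa)$.

The $C^s$ norms of the Hamiltonians of all pulses of level at least $n$ sum to at most $C_se^{C_sn}\eps_n$. In particular, all ordered subproducts of the pulses are bounded in every $C^s$ and satisfy \eqref{eq:egorov} uniformly. For large $n$ we also have:
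\begin{enumerate}[label=(K\arabic*),leftmargin=*]
\item\label{K1} The pulses of level at least $n$ together move points by at most $e^{Cn}\eps_n\le\ell_n/4$.
\item\label{K2} For $c\in\mc C_n$, the kick $(i,c)$ acts on $B(c,11\ell_n/4)$ as the composition of the flows of the fields $X_{\iota_a}$ for the times $\kappa\eps_n\xi_{i,c,a}$. These fields span $TM$. So the image of a point of this ball depends submersively on $(\xi_{i,c,a})_a$, and has density at most $C\eps_n^{-2d}$.
\end{enumerate}

A word $w\in\F_m$ acts on $M$ through the maps $f_i$. When $n$ is given, $\bar w$ denotes the \emph{truncated} action of $w$, in which all pulses of level at least $n$ are omitted.

\subsection{States and observables}\label{ss:cases}
We treat $\pi_k$ and $\Ad\pi_k$ together.
\begin{enumerate}[label=(\Roman*),leftmargin=*]
\item In the first case let $\mc M=M$, $\mc H_k=H_k$, $\UU_w=\pi_k(w)$ and $h^\flat=h$.
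\item In the second case let $\mc M=M\times\overline M$, $\mc H_k=\End(H_k)$, $\UU_w=\Ad\pi_k(w)$ and $h^\flat(x,y)=h(x)-h(y)$.
\end{enumerate}
In case (II), passing to Schwartz kernels identifies $\mc H_k$ with the space of holomorphic sections of $(L\boxtimes\overline L)^k$. So in both cases $\mc H_k$ quantizes the K\"ahler manifold $\mc M$. We write $\TT$ for its Toeplitz operators, which again satisfy \eqref{eq:prod}--\eqref{eq:second}. In case (II) we have $\TT(h\otimes h')A=T(h)AT(h')$, and so $\TT(h^\flat)A=[T(h),A]$. Thus in both cases a pulse with Hamiltonian $h$ acts on $\mc H_k$ by $\exp(-ik\TT(h^\flat))$.

Maps of $M$ act diagonally on $\mc M$. A point $z\in\mc M$ has one or two \emph{coordinates} $z^\alpha\in M$. The estimate \eqref{eq:egorov} holds on $\mc M$ for product functions. It then holds for all functions, with a larger $r$, by Fourier expansion in $\R^{2p}$. We fix such an $r\ge3$.

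To measure frequency we set
\[
D_a=k\TT(\iota_a^\flat),\qquad \Delta=\sum_{a=0}^pD_a^2,\qquad \|A\|_1^2=\langle(1+\Delta)A,A\rangle,
\]
and we let $\Pi(K)$ be the spectral projection of $\Delta$ to $(K^2,\infty)$. In case (I) we have $D_0=k$, so $\Pi(K)=1$ for $K<k$.

\subsection{Probability facts}
The next inequality follows from symmetrization and the noncommutative Khintchine inequality; see \cite[Ch.~4]{Tro}.

\begin{thm}\label{thm:khintchine}
If $Z_c$ are finitely many independent bounded random operators on a Hilbert space of dimension $D$, then
\[
\E\Big\|\sum_c(Z_c-\E Z_c)\Big\|^2\le C\log(2D)\,\E\Big(\Big\|\sum_cZ_c^*Z_c\Big\|+\Big\|\sum_cZ_cZ_c^*\Big\|\Big).
\]
\end{thm}

\section{Outline of the paper}

\subsection{The main estimate}
Haagerup's inequality \cite{Haa} says that $\|\lambda(a)\|\le(s+1)\|a\|_{\ell^2}$ when $a$ is supported on words of length $s$. Proposition \ref{prop:haagerup} is a version of this for the operators $\UU_w$ at high frequency. It uses only the kicks of level $n\approx\sqrt{\log k}$. It applies to words of length at most $t_n\approx\frac14(\log\log k)^2$ and loses a factor $e^{o(t_n)}$. Applying it to a power of $q$ gives the upper bound in \eqref{eq:main1}. It also shows that an eigenvector of $\Ad\pi_k(q)$ whose eigenvalue exceeds $\|\lambda(q)\|$ has low frequency. In Section \ref{sec:low} we show that such a vector comes from a function on $M$. The results of the introduction are deduced in Section \ref{sec:final}.

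\subsection{Description of the key step}
We cut each word near its middle and sort the terms by the kick that is met at the cut. If these groups of terms were independent and centered, Theorem \ref{thm:khintchine} would reduce the problem to words of half the length, at the cost of a power of $n$. Only $O(\log t_n)$ halvings are needed, so the total cost would be $e^{o(t_n)}$.

The groups are dependent, since a kick met by one trajectory at the cut is met by others elsewhere. We remove this dependence by coloring a sparse random set of kicks, and keeping only those trajectories that meet a colored kick at the cut and nowhere else. This is a form of decoupling by random selectors \cite{BT}. The cutoffs must not depend on the kicks being averaged, so we define them with the truncated maps. The fake stable manifolds of \cite{DD24} preserve independence in the same way, with time in place of scale.

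For this to work, different words must usually send a point to different places. Section \ref{sec:stab} proves that approximate stabilizers are cyclic. As in \cite{KH}, the difficulty is that a trajectory may return to the support of a perturbation. We handle it with Stallings foldings \cite{Sta}. Section \ref{sec:level} contains the semiclassical estimates.

\section{Approximate stabilizers}\label{sec:stab}

Let $\Omega_n$ be the event that for every $x\in M$, any two words $w$ with $|w|\le4t_n$ and $\dist(\bar wx,x)\le\ell_n^{3/4}$ commute. It depends only on the levels below $n$.

\begin{prop}\label{prop:stab}
Almost surely $\Omega_n$ holds for all large $n$, and the stabilizer in $\F_m$ of every point of $M$ is cyclic.
\end{prop}

\subsection{Bicycles}
All graphs here are finite, with oriented edges labeled by $\{1,\dots,m\}$. A graph is \emph{folded} if no two edges with the same label have the same source or the same target. A label preserving map from a folded graph is an immersion, and is injective on fundamental groups. Any graph becomes folded after repeatedly identifying offending pairs of edges. This does not increase the rank, and it preserves the image of the fundamental group in $\F_m$ \cite{Sta}.

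\begin{defn}
A \emph{bicycle} is a connected folded graph of rank $2$ without vertices of degree one. A \emph{$\delta$-realization} of a graph assigns to each vertex $v$ a point $x_v\in M$ so that $\dist(f_ix_u,x_v)\le\delta$ for each edge $u\to v$ with label $i$.
\end{defn}

Identify two distinct vertices of a bicycle $\Gamma$ and fold. The result $\Gamma'$ has rank $2$ or $3$. It has no vertices of degree one, because $\Gamma\to\Gamma'$ is a surjective immersion. If the rank is $2$, we call $\Gamma'$ a \emph{reduction} of $\Gamma$. If the rank is $3$, then the branch vertices cut $\Gamma'$ into at most six arcs. After deleting the longest arc we can still find a bicycle, with at most $5/6$ of the edges, and we call it a reduction of $\Gamma$.

A single fold identifies vertices whose positions in a $\delta$-realization are $O(\delta)$ apart. Hence, if $\Gamma$ has at most $\tau$ edges and has a $\delta$-realization with two vertices at distance at most $\delta$, then some reduction of $\Gamma$ has a $C^\tau\delta$-realization.

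\begin{lem}\label{lem:chain}
A bicycle with at most $\tau$ edges admits at most $C(\log\tau)^2$ successive reductions.
\end{lem}

\begin{proof}
The number of edges never increases. So the sequence splits into $O(\log\tau)$ blocks $\Gamma_0\to\dots\to\Gamma_J$, in each of which all steps are surjective immersions and $\Gamma_J$ has more than half as many edges as $\Gamma_0$. It suffices to show that $J\le2\log_2(2\tau)$.

Let $Y\subset\Gamma_J$ consist of the vertices and edges with at least two preimages in $\Gamma_0$, and let $Y^{s}\subset Y$ consist of those with at least $s$. Since the map is an immersion, these are subgraphs. We have $Y\neq\Gamma_J$, so the components of $Y$ have rank at most one, and $\chi(Y^s)\ge0$.

Let $Y_j$ be the preimage of $Y$ in $\Gamma_j$. The maps are bijective off the $Y_j$, and $\chi(\Gamma_j)=-1$ for every $j$. Therefore $\chi(Y_j)=\chi(Y)$. On the other hand, $\chi(Y_0)=\sum_{s\ge1}\chi(Y^s)\ge2\chi(Y)$. It follows that $\chi(Y_j)=0$ for all $j$. The components of $Y_j$ immerse in those of $Y$, so they have rank at most one. Hence each contains exactly one cycle, and there are at most two components.

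The map $Y_j\to Y_{j+1}$ is onto and not injective. An immersion of connected graphs that is onto on fundamental groups is injective. So this map either merges two components or wraps a cycle at least twice around its image. Thus the sum of $\log_2(2|\gamma|)$ over the cycles $\gamma$ of $Y_j$ drops by at least $1$ at each step.
\end{proof}

\subsection{Realizations are unlikely}

\begin{lem}\label{lem:separated}
There is $C$ such that the following holds for large $n$. Let $\Gamma$ be a bicycle with at most $\tau$ edges, and let $\delta\le C^{-\tau}\ell_n$. The probability that $\Gamma$ has a $\delta$-realization whose vertices are pairwise more than $10\ell_n$ apart is at most $C^\tau\delta^{2d}(\ell_n\eps_n)^{-4d}$.
\end{lem}

\begin{proof}
Fix a rooted spanning tree. Let $u_j\to v_j$, $j=1,2$, be the two remaining edges, with labels $i_j$. Given a realization as in the statement, choose $c_j\in\mc C_n$ within $\ell_n$ of $x_{v_j}$, and a point $x$ of a fixed $\delta$-net within $\delta$ of the root. There are at most $C\delta^{-2d}\ell_n^{-4d}$ choices of $(c_1,c_2,x)$. Fix one of them.

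Because $\Gamma$ is folded, every other edge with label $i_j$ has a target different from $v_j$. The position of that target is more than $9\ell_n$ from $c_j$. Hence the kicks $g_j=(i_j,c_j)$ are distinct, and by \ref{K1} the kick $g_j$ has no effect on any edge but $u_j\to v_j$.

Condition on all the other kicks. On the tree we have a $\delta$-realization for the maps with $g_1$ and $g_2$ omitted. So $x$ and the conditioning determine every $x_v$ to within $C^\tau\delta$. The edge $u_j\to v_j$ then requires
\[
\dist(g_jy_j,y_j')\le C^\tau\delta,
\]
where $y_j\in B(c_j,2\ell_n)$ and $y_j'$ are determined by $x$ and the conditioning. These two events are independent. By \ref{K2}, each has probability at most $(C^\tau\delta/\eps_n)^{2d}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
Let $\tau=8t_n$, let $J=O((\log\log n)^2)$ be the bound in Lemma \ref{lem:chain}, and let $R=(\log n)^2$. Put
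\[
\delta_j=\exp(-n/(2R^j)),\qquad n_j=\lceil n/R^{j+1}\rceil.
\]
We have $R^{J+1}=n^{o(1)}$. So for large $n$ and $0\le j\le J$,
\[
C^\tau\delta_j\le\ell_{n_j},\qquad C^\tau\ell_{n_j}\le\delta_{j+1},\qquad \log(\ell_{n_j}\eps_{n_j})^{-1}=o(\log\delta_j^{-1}).
\]
There are at most $C^\tau$ bicycles with at most $\tau$ edges. Apply Lemma \ref{lem:separated} to each of them at each level $n_j$. Outside an event of probability at most $e^{-\sqrt n}$, every $\delta_j$-realization of such a bicycle has two vertices within $10\ell_{n_j}$. Some reduction of the bicycle then has a $\delta_{j+1}$-realization. A $\delta_0$-realization would thus lead to $J+1$ successive reductions, which is impossible.

By Borel--Cantelli, almost surely for large $n$ no bicycle with at most $8t_n$ edges has an $\ell_n^{1/2}$-realization. Now suppose that two noncommuting words violate $\Omega_n$, or have length at most $4t_n$ and fix a common point. By \ref{K1}, the wedge of two loops spelling these words has a $C\ell_n^{3/4}$-realization. After folding, it contains a bicycle with a $C^\tau\ell_n^{3/4}$-realization. This is a contradiction. Finally, pairwise commuting elements of $\F_m$ lie in a cyclic subgroup.
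\end{proof}

\subsection{Counting words}

\begin{cor}\label{cor:count}
Let $n$ be large, write $t=t_n$, and suppose that $\Omega_n$ holds. Let $x,y\in M$.
\begin{enumerate}[leftmargin=*]
\item At most $9t$ words $g$ satisfy $|g|\le2t$ and $\dist(\bar gx,y)\le\ell_n^{4/5}$.
\item Fix lengths $s_1\ge0$ and $s_2\ge1$ with $s_1+s_2\le t$. At most $9t$ reduced products $w_2w_1$ with $|w_j|=s_j$ satisfy $\dist(\bar w_2\bar w_1x,\bar w_1y)\le\ell_n^{9/10}$.
\end{enumerate}
\end{cor}

\begin{proof}
Words of length at most $2t$ are $C^t$-Lipschitz, and $C^t=\ell_n^{-o(1)}$.

For (1), fix one such word $g_0$. By $\Omega_n$, the elements $g_0^{-1}g$ lie in a cyclic subgroup. Such a subgroup has at most $8t+1$ elements of length at most $4t$.

For (2), the element $g=w_1^{-1}w_2w_1$ is one of those counted in (1). For large $N$, the reduced form of $g^{-N}=w_1^{-1}w_2^{-N}w_1$ begins with $w_1^{-1}$. So $g$ determines $w_1$, and then also $w_2$.
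\end{proof}

\section{Estimates at a fixed level}\label{sec:level}

In this section and the next, $n$ is large and we write $\ell,\eps,t$ for $\ell_n,\eps_n,t_n$. We work in either case of \S\ref{ss:cases}. All operators act on
\[
\mc H=\bigoplus_{e^{n^2}\le k<e^{(n+1)^2}}\mc H_k,\qquad\text{where}\quad\log\dim\mc H\le Cn^2,\quad k^{-1}\le\eps.
\]
A function on $\mc M$ is \emph{moderate} if its $C^r$ norm is at most $e^{Cn}$. We write $S\approx S'$ if $\|S-S'\|\le e^{Cn}\eps$. Such errors may be summed over $\mc C_n$ and over all words of length at most $t$.

\subsection{Localization in space}
A \emph{basic factor} is the action on $\mc H$ of a truncated generator, of an ordered product of some of the pulses of level at least $n$ of one $V^i$, or of the inverse of one of these. A product $S$ of at most $3t$ basic factors is \emph{admissible}. Its \emph{type} is the word formed by its truncated generators. For example, $\UU_w$ is admissible of type $w$ if $|w|\le t$.

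\begin{lem}\label{lem:space}
Let $b$ and $b_w$ be moderate functions.
\begin{enumerate}[leftmargin=*]
\item If $S$ is admissible of type $w$, then $S^*\TT(b)S\approx\TT(b\circ\bar w)$.
\item Let $G$ be the kick $(i,c)$, with $c\in\mc C_n$. If $b$ vanishes whenever some coordinate lies in $B(c,4\ell)$, then $G^{\pm1}\TT(b)\approx\TT(b)\approx\TT(b)G^{\pm1}$.
\item If $b_w\ge0$ and $\sum_{|w|\le t}b_w\circ\bar w\le N$, then $\sum_w\UU_w^*\TT(b_w)\UU_w\le N+1$.
\end{enumerate}
\end{lem}

\begin{proof}
Iterating \eqref{eq:egorov} gives an error $C^tk^{-1}|b|_r$. By \ref{K1}, the classical map of $S$ is within $C^te^{Cn}\eps$ of $\bar w$. This proves (1), and (3) follows by positivity of $\TT$. For (2), each pulse $G_a$ of $G$ satisfies
\[
\|(G_a^{\pm1}-1)\TT(b)\|\le k\eps\|\TT(\varphi_{c,a}^\flat)\TT(b)\|\le e^{Cn}\eps
\]
by \eqref{eq:prod}, because $\varphi^\flat_{c,a}b=0$. Sum over $a$, and take adjoints for the other side.
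\end{proof}

\subsection{Localization in frequency}

\begin{lem}\label{lem:freq}
The following hold for all $A\in\mc H$.
\begin{enumerate}[leftmargin=*]
\item $\|k\TT(h^\flat)A\|\le C|h|_3\|A\|_1$ for $h\in C^\infty(M)$.
\item $\|\TT(b)A\|_1\le C|b|_2\|A\|_1$, and $\|SA\|_1\le C\|A\|_1$ for each basic factor $S$.
\item $\|D_aA\|_1\le C(\|\Delta A\|+\|A\|)$.
\end{enumerate}
\end{lem}

\begin{proof}
We can write $h^\flat=\sum_ab_a\iota_a^\flat$ with $|b_a|_2\le C|h|_3$. In case (I) take $b_0=h$. In case (II) extend $h$ to $\R^p$ and integrate its gradient along segments. Then (1) follows from \eqref{eq:prod}.

By \eqref{eq:prod}, $\|[D_a,\TT(b)]\|\le C|b|_2$. If $S$ has classical map $f$, then $S^*D_aS=k\TT((\iota_a\circ f)^\flat)+O(1)$ by \eqref{eq:egorov}. Together with (1), these give (2).

By \eqref{eq:comm} and (1), $\|[D_a,D_b]A\|\le C\|A\|_1$. Put $Q^2=\|A\|_1^2+\sum_{a,b}\|D_aD_bA\|^2$. Commuting $D_a$ past $D_b$ twice gives
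\[
\sum_{a,b}\|D_aD_bA\|^2=\sum_{a,b}\langle D_a^2A,D_b^2A\rangle+O(Q\|A\|_1)=\|\Delta A\|^2+O(Q\|A\|_1).
\]
Hence $Q\le C(\|\Delta A\|+\|A\|_1)$, which gives (3).
\end{proof}

Put $\Pi_j=\Pi(\eps^{-2-j})$ for $j\ge0$. Let $S$ be a product of boundedly many admissible operators and Toeplitz operators of moderate functions. By part (2), $\|S^*A\|_1\le e^{Cn}\|A\|_1$. Therefore $\Pi_jS^*(1-\Pi_{j'})\approx0$ for $j'<j$, that is,
\begin{equation}\label{eq:highstays}
S\Pi_j\approx\Pi_{j'}S\Pi_j\qquad(j'<j).
\end{equation}

\subsection{The mean of a kick}
The next lemma says that a kick is centered at high frequency.

\begin{lem}\label{lem:mean}
Let $G$ be the kick $(i,c)$, with $c\in\mc C_n$. If $\theta$ is moderate and is supported where $z^1\in B(c,2\ell)$, then $(\E G^{\pm1})\TT(\theta)\Pi_0\approx0$.
\end{lem}

\begin{proof}
We treat $G$; the proof for $G^{-1}$ is the same. Write $G=G_p\cdots G_0$, where $G_a=\exp(-i\kappa\eps\xi_aE_a)$ and $E_a=k\TT(\varphi_{c,a}^\flat)$. The operator $G_aE_a$ is a derivative in $\xi_a$, so $\|\E(G_aE_a)\|\le(\kappa\eps)^{-1}$. Let $S=G_{a-1}\cdots G_0$, with classical map $f$. Then
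\[
GE_a=G_p\cdots G_aE_aS+G(E_a-S^*E_aS).
\]
By \eqref{eq:egorov}, $E_a-S^*E_aS=k\TT((\varphi_{c,a}-\varphi_{c,a}\circ f)^\flat)+O(e^{Cn})$. Also $|\varphi_{c,a}-\varphi_{c,a}\circ f|_3\le e^{Cn}\eps$. Independence of the pulses and Lemma \ref{lem:freq}(1) now give
\begin{equation}\label{eq:byparts}
\|(\E G)E_aA\|\le e^{Cn}\big(\eps^{-1}\|A\|+\eps\|A\|_1\big).
\end{equation}

On the support of $\theta$ we have $\iota_b^\flat=\varphi_{c,b}^\flat$ in case (I), and $\iota_b^\flat=\varphi_{c,b}^\flat-\iota_b(z^2)\varphi_{c,0}^\flat$ in case (II). So by \eqref{eq:prod}, $\TT(\theta)D_b=\sum_aE_a\TT(h_{ab})+O(e^{Cn})$ with moderate functions $h_{ab}$. By Lemma \ref{lem:freq}(2), the bound \eqref{eq:byparts} therefore also holds with $\TT(\theta)D_b$ in place of $E_a$.

Finally, a unit vector $A=\Pi_0A$ equals $\sum_bD_bA_b$, where $A_b=D_b\Delta^{-1}A$. We have $\|A_b\|\le\eps^2$, and $\|A_b\|_1\le C$ by Lemma \ref{lem:freq}(3). The lemma follows.
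\end{proof}

\section{The Haagerup inequality}\label{sec:haagerup}

\subsection{The inequality with variable coefficients}
The induction introduces cutoffs, so we allow the coefficients to be functions. For a family $a=(a_w)_{|w|=s}$ of smooth functions on $\mc M$, put
\[
S(a)=\sum_{|w|=s}\UU_w\TT(a_w),\qquad [a]_j^2=\sum_{|w|=s}\Big(|a_w|_0^2+\eps e^{C_0nj}|a_w|_r^2\Big).
\]
The second term absorbs the semiclassical errors. Let $\E_n$ denote expectation over the variables of level $n$, with all other variables fixed.

\begin{prop}\label{prop:haagerup}
(Haagerup Inequality) There is $C_0$ such that the following holds on $\Omega_n$ for large $n$. If $j\ge0$, $s\le\min\{t,2^j+2\}$, and $a$ does not depend on the variables of level $n$, then
\[
\E_n\|S(a)\Pi_j\|^2\le n^{3(j+1)}[a]_j^2.
\]
\end{prop}

\begin{proof}
For $s\le3$ there are boundedly many words and the claim is clear. This covers $j=0$. Let $j\ge1$ and $s\ge4$, and assume the claim for $j-1$. Normalize $a$ so that $\max_w|a_w|_r=1$. Then $[a]_j^2\ge\eps$, so an error $\approx0$ has norm at most $[a]_j$. The constants $C$ below do not depend on $j$ or $C_0$.

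\smallskip
\noindent\textbf{Step 1.} (Cutting the words) Split $S(a)$ into $2m$ sums according to the $\lceil s/2\rceil$th letter to be applied, which we call the middle letter. Consider the sum in which this letter is a given one of $f_i^{\pm1}$. Write $w=vu$, cutting just after the middle letter if it is $f_i$, and just before it if it is $f_i^{-1}$. The lengths of $u$ and $v$ are fixed, and both are at most $2^{j-1}+2$. By Lemma \ref{lem:space}(1), our sum is
\[
\approx\sum_{v,u}\UU_v\TT(a_{v,u})\UU_u,\qquad a_{v,u}=a_{vu}\circ\bar u^{-1}.
\]
All sums run over the pairs $(v,u)$ that arise in this way.

If the trajectory is at $z$ at the cut, its other points are $\bar gz$, where $g$ runs over the set $P_{v,u}$ of nontrivial suffixes of $v$ and of $u^{-1}$. The pulses of level $n$ come at the end of a generator and at the beginning of an inverse generator, up to basic factors of trivial type. In this sense each occurrence of a kick in $\UU_w$ is located at a point of the trajectory. Since $w$ is reduced, the only kicks $(i,c)$ located at the cut belong to the middle letter.

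Define
\[
\zeta_{v,u}(z)=\prod_{g\in P_{v,u}}\prod_{\alpha,\beta}\Big(1-\psi\big(\dist(\bar gz^\alpha,z^\beta)/5\ell\big)\Big).
\]
This function is moderate. It vanishes if one of these distances is at most $15\ell$, and it equals $1$ if all of them are at least $20\ell$.

\smallskip
\noindent\textbf{Step 2.} (Trajectories that return to the cut) We first bound
\[
S'=\sum_{v,u}\UU_v\TT\big(a_{v,u}(1-\zeta_{v,u})\big)\UU_u.
\]
Choose a moderate function $b_u\colon\mc M\to[0,1]$ that equals $1$ on $\bigcup_v\{\zeta_{v,u}\ne1\}$ and vanishes outside the $\ell$-neighborhood of this set. Define $b_v'$ in the same way from the union over $u$.

Suppose $b_u(\bar uz)\ne0$. Then for some $v$, the trajectory of $z$ under $vu$ has coordinates within $C^t\ell\le\ell^{9/10}$ of each other at two different times, one of which is the cut. There are at most $4t$ choices for the other time and the two coordinates. For each choice, Corollary \ref{cor:count}(2) leaves at most $9t$ possibilities for $u$. Hence $\sum_ub_u\circ\bar u\le36t^2$. Applying this to the inverse words gives $\sum_vb_v'\circ\bar v^{-1}\le36t^2$.

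Let $A,A'$ be unit vectors, regarded as sections over $\mc M$. By Cauchy--Schwarz and Lemma \ref{lem:space}(3),
\[
|\langle S'A,A'\rangle|\le\sum_{v,u}|a_{v,u}|_0\Big(\int b_u|\UU_uA|^2\Big)^{1/2}\Big(\int b_v'|\UU_v^*A'|^2\Big)^{1/2}\le Ct^2[a]_j.
\]

\smallskip
\noindent\textbf{Step 3.} (Coloring) Let $\sigma\subset\mc C_n$ be an auxiliary random set, containing each point independently with probability $1/t$. We call the kicks $(i,c)$ with $c\in\sigma$ \emph{colored}. Let $\{\chi_c\}$ be a moderate partition of unity on $M$ subordinate to the balls $B(c,2\ell)$. Let $\gamma_c\colon\mc M\to[0,1]$ be moderate, equal to $0$ if some coordinate lies in $B(c,4\ell)$, and equal to $1$ if no coordinate lies in $B(c,6\ell)$. For $c\in\sigma$ define
\[
\theta_c(z)=\chi_c(z^1)\prod_{c'\in\sigma\setminus\{c\}}\gamma_{c'}(z).
\]
Also define
\[
\beta_{v,u}(z)=\prod_{g\in P_{v,u}}\prod_{c'\in\sigma}\gamma_{c'}(\bar gz),\qquad
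\mu_{v,u}=\E_\sigma\Big[\beta_{v,u}\sum_{c\in\sigma}\theta_c\Big].
\]
All of these functions are moderate.

Let $z$ be in the support of $\zeta_{v,u}$, and suppose $\chi_c(z^1)\neq0$. Then $\gamma_c(\bar gz)=1$ for all $g\in P_{v,u}$. At most $Ct$ other points $c'$ have $\gamma_{c'}\ne1$ somewhere on the trajectory. With probability at least $t^{-1}(1-t^{-1})^{Ct}$, the set $\sigma$ contains $c$ and none of these points. Hence $\mu_{v,u}(z)\ge1/(Ct)$.

Put $a'_{v,u}=a_{v,u}\zeta_{v,u}\beta_{v,u}/\mu_{v,u}$. Then
\begin{equation}\label{eq:newsymbol}
|a'_{v,u}|_0\le Ct|a_{vu}|_0,\qquad|a'_{v,u}|_r\le e^{Cn}|a_{vu}|_r,
\end{equation}
and the part of our sum left after Step 2 is exactly $\E_\sigma\sum_{c\in\sigma}Y_c$, where
\[
Y_c=\sum_{v,u}\UU_v\TT(\theta_ca'_{v,u})\UU_u.
\]
By convexity it suffices to bound $\E_n\|\sum_cY_c\Pi_j\|^2$ for each fixed $\sigma$. Note that $\theta_c$ and $a'_{v,u}$ do not depend on the variables of level $n$.

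\smallskip
\noindent\textbf{Step 4.} (Independence and centering) Let $\widetilde\UU_w$ be $\UU_w$ with all colored kicks omitted. Let $G_c$ be the kick $(i,c)$, and let $R_c$ be the product of the uncolored kicks of $V^i$ that follow it.

In each term of $Y_c$ we delete the occurrences of colored kicks one at a time, keeping only $G_c^{\pm1}$ in the middle letter. To delete an occurrence, move the Toeplitz factor next to it by Lemma \ref{lem:space}(1) and apply Lemma \ref{lem:space}(2). The required vanishing is provided by $\theta_c$ at the cut and by $\beta_{v,u}$ elsewhere. What remains of the colored kicks is a factor $R_cG_c^{\pm1}R_c^*$ at the cut. This factor has trivial type, so it commutes with the Toeplitz factor up to an error $\approx0$. Thus
\[
Y_c\approx Z_c:=\sum_{v,u}\widetilde\UU_v\,R_cG_c^{\pm1}R_c^*\,\TT(\theta_ca'_{v,u})\widetilde\UU_u.
\]

Conditionally on the uncolored kicks, the $Z_c$ are independent. By \eqref{eq:prod}, Lemma \ref{lem:space}(1) and \eqref{eq:highstays},
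\[
R_c^*\TT(\theta_ca'_{v,u})\widetilde\UU_u\Pi_j\approx\TT(\theta_c)\,\Pi_0\,R_c^*\TT(a'_{v,u})\widetilde\UU_u\Pi_j.
\]
So by Lemma \ref{lem:mean}, the conditional mean of $Z_c\Pi_j$ is $\approx0$. Apply Theorem \ref{thm:khintchine} conditionally to the operators $Z_c\Pi_j$, and then replace $Z_c$ by $Y_c$. This gives
\begin{equation}\label{eq:rowcol}
\E_n\Big\|\sum_cY_c\Pi_j\Big\|^2\le Cn^2\,\E_n\Big(\Big\|\sum_c\Pi_jY_c^*Y_c\Pi_j\Big\|+\Big\|\sum_cY_c\Pi_jY_c^*\Big\|\Big)+[a]_j^2.
\end{equation}

\smallskip
\noindent\textbf{Step 5.} (The variances) By Corollary \ref{cor:count}(1) and Lemma \ref{lem:space}(3), $\sum_v\UU_v\TT(\theta_c)\UU_v^*\le10t$. Also $\TT(\theta_c)\ge0$ and $\sum_c\TT(\theta_c)\le1$. So for any vectors $A_v$, Cauchy--Schwarz gives
\begin{equation}\label{eq:orth}
\sum_c\Big\|\sum_v\UU_v\TT(\theta_c)A_v\Big\|^2\le10t\sum_{c,v}\langle\TT(\theta_c)A_v,A_v\rangle\le10t\sum_v\|A_v\|^2.
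\end{equation}
The same holds with the operators $\UU_u^*$ in place of the $\UU_v$.

Put $W_v=\sum_u\UU_u\TT(a'_{v,u}\circ\bar u)$ and $W_u'=\sum_v\UU_v\TT(a'_{v,u})$. By \eqref{eq:prod}, Lemma \ref{lem:space}(1) and \eqref{eq:highstays},
\[
Y_c\Pi_j\approx\sum_v\UU_v\TT(\theta_c)W_v\Pi_j,\qquad
(Y_c\Pi_j)^*\approx\Pi_j\sum_u\UU_u^*\TT(\theta_c)(W_u'\Pi_{j-1})^*.
\]
By \eqref{eq:orth}, the sum of the two norms on the right of \eqref{eq:rowcol} is therefore at most
\[
Ct\Big(\sum_v\|W_v\Pi_{j-1}\|^2+\sum_u\|W_u'\Pi_{j-1}\|^2\Big)+[a]_j^2.
\]
The induction hypothesis applies to each $W_v$ and $W_u'$. If $C_0$ is large enough, then by \eqref{eq:newsymbol} the two sums have expectation at most $Ct^2n^{3j}[a]_j^2$.

Adding the bound from Step 2 and summing over the middle letter, we get
\[
\E_n\|S(a)\Pi_j\|^2\le C\big(t^4+n^2t^3n^{3j}\big)[a]_j^2\le n^{3(j+1)}[a]_j^2.\qedhere
\]
\end{proof}

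\subsection{An almost sure bound}
Let $K_n=\exp(n^{3/2})$. For $k\ge e^{n^2}$ we have $K_{n+1}\le k^{o(1)}$.

\begin{cor}\label{cor:high}
Let $q\in\C[\F_m]$ be supported on words of length at most $b\ge1$, and put $N_n=\lfloor t_n/b\rfloor$. Almost surely, in both cases of \S\ref{ss:cases},
\[
\max_{e^{n^2}\le k<e^{(n+1)^2}}\big\|q(\UU)^{N_n}\,\Pi(K_n)\big\|_{\mc H_k}\le\big(\|\lambda(q)\|+o(1)\big)^{N_n}.
\]
\end{cor}

\begin{proof}
The coefficients $a_w$ of $q^{N_n}$ satisfy $\sum_w|a_w|^2\le\|\lambda(q)\|^{2N_n}$. Apply Proposition \ref{prop:haagerup} to each length $s\le t_n$, with $j=\lceil\log_2t_n\rceil$. For large $n$ we have $\eps e^{C_0nj}\le1$ and $\eps^{-2-j}\le K_n$. So on $\Omega_n$ the square of the left side has expectation at most $n^{C\log\log n}\|\lambda(q)\|^{2N_n}$. Now use Markov's inequality, Borel--Cantelli and Proposition \ref{prop:stab}, and note that $n^{C\log\log n}=e^{o(t_n)}$.
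\end{proof}

\section{Observables of low frequency}\label{sec:low}

We now work in case (II). The Berezin symbol of $A\in\End(H_k)$ is $\hat A(x)=\langle Ae_x,e_x\rangle$. It satisfies $\int\hat A\,d\nu=\tr A$ and
\[
\mathfrak d(A):=\|A\|^2-\int|\hat A|^2d\nu=\int\|Ae_x-\hat A(x)e_x\|^2d\nu(x)\ge0.
\]
In particular $\mathfrak d(A^*)=\mathfrak d(A)$.

\begin{prop}\label{prop:low}
Suppose that $A_k\in\End(H_k)$, $\|A_k\|\le1$ and $\|A_k\|_1=o(\sqrt k)$. Then $\mathfrak d(A_k)\to0$. Moreover, for each fixed word $w$, the symbol of $\Ad\pi_k(w)A_k$ differs from $\hat A_k\circ w^{-1}$ by $o(1)$ in $L^2(\nu)$.
\end{prop}

\begin{proof}
\noindent\textbf{Step 1.} We claim that, uniformly in $y\in M$ and $u\in H_k$,
\begin{equation}\label{eq:well}
\int\big(k\dist(x,y)^2-2d\big)|u(x)|^2\,d\vol(x)\ge\|u\|^2-|\langle u,e_y\rangle|^2-o(1)\|u\|^2.
\end{equation}
Fix a large $R$. Take normal holomorphic coordinates $z$ and a normal holomorphic frame at $y$. On the ball $|z|\le R/\sqrt k$, up to factors $1+o(1)$, we have $\dist^2=2|z|^2$, the metric of $L^k$ is $e^{-k|z|^2}$, and $\vol$ is $2^d$ times Lebesgue measure.

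On this ball expand $u$ into homogeneous polynomials $u_j$. They are orthogonal for every radial weight. The mean of $2k|z|^2$ over the ball with respect to $|u_j|^2e^{-k|z|^2}$ depends only on $j$ and $R$. It increases with $j$, and it tends to $2d+2j$ as $R\to\infty$. Outside the ball, $k\dist^2\ge2d+1$. Finally, the squared norm of $u_0$ on the ball is at most $(2\pi/k)^d|u(y)|^2=(1+o(1))|\langle u,e_y\rangle|^2$. Letting $k\to\infty$ and then $R\to\infty$ gives \eqref{eq:well}.

\smallskip
\noindent\textbf{Step 2.} Since $\iota$ is isometric, $\sum_a|\nabla\iota_a^\flat|^2=4d$ on $\mc M$. So \eqref{eq:second} gives
\[
\Delta=k\,\TT\big(k\dist(x,y)^2-2d\big)+O(1).
\]
Apply \eqref{eq:well} to $u=A_ke_y$ and integrate with respect to $d\nu(y)$. We obtain
\[
\mathfrak d(A_k)\le k^{-1}\langle\Delta A_k,A_k\rangle+o(1)=o(1).
\]

\smallskip
\noindent\textbf{Step 3.} Write $A=A_k$, $U=\pi_k(w)$ and $A'=UAU^*$. By Lemma \ref{lem:freq}(2), Step 2 also applies to $A'$. We compare both sides of $\langle UAe_x,e_y\rangle=\langle Ue_x,A'^*e_y\rangle$ with multiples of $\langle Ue_x,e_y\rangle$, and find
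\begin{equation}\label{eq:intertwine}
\iint|\hat A(x)-\hat A'(y)|^2\,|\langle Ue_x,e_y\rangle|^2\,d\nu(x)\,d\nu(y)\le2\mathfrak d(A)+2\mathfrak d(A')=o(1).
\end{equation}
In the same way,
\begin{equation}\label{eq:slow}
\iint|\hat A'(x')-\hat A'(y)|^2\,|\langle e_{x'},e_y\rangle|^2\,d\nu(x')\,d\nu(y)=o(1).
\end{equation}

Consider the probability measure $|\langle Ue_x,e_y\rangle|^2d\nu(y)$. By \eqref{eq:egorov} and \eqref{eq:bergman}, the mean of $\dist(y,wx)^2$ under it is $O(1/k)$. So for some fixed $R$, at least half of its mass lies in $B(wx,R/\sqrt k)$. On this ball, \eqref{eq:overlap} gives $|\langle Ue_x,e_y\rangle|^2\le1\le C_R|\langle e_{wx},e_y\rangle|^2$. Integrate the inequality
\[
|\hat A(x)-\hat A'(wx)|^2\le2|\hat A(x)-\hat A'(y)|^2+2|\hat A'(wx)-\hat A'(y)|^2
\]
over the ball with respect to this measure, and then with respect to $d\nu(x)$. The map $w$ preserves $\nu$ up to a factor $1+o(1)$. Hence \eqref{eq:intertwine} and \eqref{eq:slow} finish the proof.
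\end{proof}

\section{Convergence theorems}\label{sec:final}

Define $J_k\colon C^\infty(M)\to\End(H_k)$ by $J_kh=(2\pi/k)^{d/2}T(h)$. By \eqref{eq:prod}, \eqref{eq:bergman} and \eqref{eq:egorov},
\begin{equation}\label{eq:J}
\|J_kh\|^2=\|h\|_{L^2}^2+O(k^{-1}|h|_2^2),\qquad
\|\Ad\pi_k(w)J_kh-J_k\pcl(w)h\|\le C^{|w|}k^{-1}|h|_r.
\end{equation}

\subsection{Strong convergence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Passing to $q^*q$ and using a countable dense set of coefficients, it is enough to treat one self-adjoint $q$. Put $\rho=\|\lambda(q)\|$.

We begin with the lower bounds. By Proposition \ref{prop:stab}, stabilizers are cyclic. A cyclic subgroup of $\F_m$ has conjugates all of whose nontrivial elements are arbitrarily long. So for each $R$ there is $x\in M$ for which the points $wx$, $|w|\le R$, are distinct. By \eqref{eq:egorov} and \eqref{eq:bergman}, the section $\pi_k(w)e_x$ concentrates at $wx$. These sections are therefore asymptotically orthonormal, and testing on their span gives $\liminf\|\pi_k(q)\|\ge\rho$. Using instead the translates of a mean zero function supported near $x$ gives
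\begin{equation}\label{eq:regular}
\big\|\pcl(q)|_{L^2_0}\big\|\ge\rho.
\end{equation}
If $h$ is smooth with mean zero, then $J_kh$ is within $o(1)$ of $\End_0(H_k)$. So \eqref{eq:J} gives the lower bound in \eqref{eq:main2}.

In case (I) we have $\Pi(K_n)=1$ for $k\ge e^{n^2}$. Hence Corollary \ref{cor:high} gives the upper bound in \eqref{eq:main1}.

It remains to prove the upper bound in \eqref{eq:main2}. Let $\rho'>\rho$. Along some sequence of $k$, let $A_k$ be unit eigenvectors of $\Ad\pi_k(q)$, with eigenvalues $|\mu_k|\ge\rho'$. Define $n$ by $e^{n^2}\le k<e^{(n+1)^2}$. The adjoint of the bound in Corollary \ref{cor:high} gives
\[
\|\Pi(K_n)A_k\|\le\big((\rho+o(1))/\rho'\big)^{N_n}\to0.
\]
Proposition \ref{prop:low} applies to $(1-\Pi(K_n))A_k$, because $K_n=o(\sqrt k)$. Since $A\mapsto\hat A$ is a contraction into $L^2(\nu)$, its conclusions also hold for $A_k$. Thus the functions $h_k=(k/2\pi)^{d/2}\hat A_k$ satisfy
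\begin{equation}\label{eq:quasimode}
\|h_k\|_{L^2}\to1,\qquad\|\pcl(q)h_k-\mu_kh_k\|_{L^2}\to0.
\end{equation}
If $A_k$ is traceless, then $\int h_k\,d\vol\to0$, and so $\limsup|\mu_k|\le\|\pcl(q)|_{L^2_0}\|$. Together with \eqref{eq:regular}, this completes the proof.
\end{proof}

\subsection{The classical gap}
Write $P=\pcl(q_0)$.

\begin{lem}\label{lem:essential}
Almost surely the essential spectrum of $P$ is contained in $[-\rho_m,\rho_m]$.
\end{lem}

\begin{proof}
The fields $X_{\iota_a}$ preserve volume and $\sum_a|X_{\iota_a}h|^2=|\nabla h|^2$. So the positive Laplacian of $M$ is $\Delta_M=-\sum_aX_{\iota_a}^2$. Let $Q_n$ be the spectral projection of $\Delta_M^{1/2}$ to $(K_n^2,K_{n+1}^2]$, and take $k=\lceil e^{n^2}\rceil$.

Let $h=Q_nh$ be a unit vector. Then $h=\sum_aX_{\iota_a}h_a$, where $h_a=-X_{\iota_a}\Delta_M^{-1}h$ has norm at most $K_n^{-2}$. By Sobolev embedding, the $C^r$ norms of $h$ and $h_a$ are $k^{o(1)}$. By \eqref{eq:comm},
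\[
J_kh=i\sum_aD_aJ_kh_a+O(k^{-1+o(1)}),
\]
and hence $\|(1-\Pi(K_n))J_kh\|\le C/K_n$. Now \eqref{eq:J} and Corollary \ref{cor:high} give $\|P^{t_n}Q_n\|\le(\rho_m+o(1))^{t_n}$.

Let $\rho'>\rho_m$, and let $E$ be the spectral projection of $|P|$ to $[\rho',1]$. Then $\|EQ_n\|\le((\rho_m+o(1))/\rho')^{t_n}$, which is summable in $n$. So $E$ is compact, and has finite rank.
\end{proof}

\begin{lem}\label{lem:gap}
Almost surely $\|P|_{L^2_0}\|<1$.
\end{lem}

\begin{proof}
Otherwise, by Lemma \ref{lem:essential}, there are a sign and a nonconstant real function $h$ with $h\circ f_j^{-1}=\pm h$ for all $j$. Replacing $h$ by the indicator of a superlevel set, or by its sign, we may assume that it takes values in $\{-1,0,1\}$. We will show that almost surely every such $h$ is locally constant. As $M$ is connected, this is a contradiction.

For large $n$ and $c\in\mc C_n$, let $B=B(c,5\ell_n)$. Let $\mc V(i,c)$ be the space of $u\in L^2(M)$ such that $u\circ f_j^{-1}=\pm u$ holds on $M$ for $j\ne i$, and holds off $B$ for $j=i$. By \ref{K1}, this space does not depend on the kick $(i,c)$.

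\smallskip
\noindent\textbf{Step 1.} We show that each $x\in M$ is within $\ell_n$ of some $c\in\mc C_n$, with $n$ large, such that $\mc V(i,c)$ is finite dimensional for some $i$. The stabilizer of $x$ is cyclic, so $x$ is not periodic for some $f_j$. Take $i\ne j$, and take any $c\in\mc C_n$ within $\ell_n$ of $x$.

Given $N$, the sets $B,f_jB,\dots,f_j^{N-1}B$ are disjoint once $n$ is large. If $u\in\mc V(i,c)$ is a unit vector, then $|u|$ is $f_j$-invariant, so $\int_B|u|^2\le1/N$. The function $u\circ f_i^{-1}$ has the same norm as $u$ off $B$, and hence also on $B$. Therefore
\[
\langle(1\mp P)u,u\rangle=\frac1{2m}\|u\circ f_i^{-1}\mp u\|^2\le\frac2{mN}.
\]
For large $N$, Lemma \ref{lem:essential} shows that this can only hold on a finite dimensional space.

\smallskip
\noindent\textbf{Step 2.} Fix one of the countably many pairs $(i,c)$, and condition on all the other kicks. Suppose that $\mc V(i,c)$ is finite dimensional. Then it contains only finitely many functions with values in $\{-1,0,1\}$. Suppose that one of them, $h$, satisfies $h\circ f_i^{-1}=\pm h$ for a set of positive measure of values of $\xi=(\xi_{i,c,a})_a$.

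Write $f_i=R\circ g_\xi\circ R'$, where $g_\xi$ is the kick. For each smooth $u$, the smooth function
\[
\xi\mapsto\int(h\circ R'^{-1})\,(u\circ g_\xi)\,d\vol
\]
is constant on that set. So its gradient vanishes at a density point. This means that $h\circ R$ is annihilated, as a distribution, by the divergence free fields $(\partial_{\xi_a}g_\xi)\circ g_\xi^{-1}$. By \ref{K2} these fields span $TM$ over $B(c,5\ell_n/2)$. By \ref{K1}, $h$ is constant on $B(c,2\ell_n)$. Together with Step 1, this proves the lemma.
\end{proof}

\subsection{Quantum expansion}

\begin{proof}[Proof of Corollary \ref{cor:expander}]
The two limits follow from Theorem \ref{thm:main} with $q=q_0$, and the strict inequality is Lemma \ref{lem:gap}.

Suppose that for infinitely many $k$, the channel $\Phi_k$ has $N$ orthonormal eigenvectors with eigenvalues of modulus greater than $\rho_m+\eta$. The nonnegative quadratic form $\mathfrak d$ tends to zero on each of them, and hence on their span. So the corresponding functions in \eqref{eq:quasimode} are asymptotically orthonormal. It follows that $N$ is at most the rank of the spectral projection of $|P|$ to $[\rho_m+\eta/2,1]$. This rank is finite by Lemma \ref{lem:essential}.
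\end{proof}

\begin{thebibliography}{MOP20}

\bibitem[BC19]{BC19} C.~Bordenave and B.~Collins, \emph{Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. \textbf{190} (2019).

\bibitem[BC24]{BC24} C.~Bordenave and B.~Collins, \emph{Strong asymptotic freeness for independent uniform variables on compact groups associated to nontrivial representations}, Invent. Math. \textbf{237} (2024).

\bibitem[BG08]{BG} J.~Bourgain and A.~Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $\SU(2)$}, Invent. Math. \textbf{171} (2008).

\bibitem[BMS94]{BMS} M.~Bordemann, E.~Meinrenken and M.~Schlichenmaier, \emph{Toeplitz quantization of K\"ahler manifolds and $gl(N)$, $N\to\infty$ limits}, Comm. Math. Phys. \textbf{165} (1994).

\bibitem[BT87]{BT} J.~Bourgain and L.~Tzafriri, \emph{Invertibility of ``large'' submatrices with applications to the geometry of Banach spaces and harmonic analysis}, Israel J. Math. \textbf{57} (1987).

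\bibitem[CM14]{CM} B.~Collins and C.~Male, \emph{The strong asymptotic freeness of Haar and deterministic matrices}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014).

\bibitem[CP15]{CP} L.~Charles and L.~Polterovich, \emph{Sharp correspondence principle and quantum measurements}, arXiv:1510.02450.

\bibitem[DD24]{DD24} J.~DeWitt and D.~Dolgopyat, \emph{Expanding on average diffeomorphisms of surfaces: exponential mixing}, preprint, 2024.

\bibitem[DD25]{DD25} J.~DeWitt and D.~Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, preprint, 2025.

\bibitem[DDZ26]{DDZ} J.~DeWitt, D.~Dolgopyat and Z.~Zhang, \emph{Ergodicity of (co)expanding on average random dynamical systems}, arXiv:2605.21199.

\bibitem[Fis06]{Fis} D.~Fisher, \emph{$\mathrm{Out}(F_n)$ and the spectral gap conjecture}, Int. Math. Res. Not. (2006).

\bibitem[GE08]{GE} D.~Gross and J.~Eisert, \emph{Quantum Margulis expanders}, Quantum Inf. Comput. \textbf{8} (2008).

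\bibitem[GJS99]{GJS} A.~Gamburd, D.~Jakobson and P.~Sarnak, \emph{Spectra of elements in the group ring of $\SU(2)$}, J. Eur. Math. Soc. \textbf{1} (1999).

\bibitem[Haa79]{Haa} U.~Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979).

\bibitem[Has07]{Has} M.~B.~Hastings, \emph{Random unitaries give quantum expanders}, Phys. Rev. A \textbf{76} (2007).

\bibitem[HT05]{HT} U.~Haagerup and S.~Thorbj\o rnsen, \emph{A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group}, Ann. of Math. \textbf{162} (2005).

\bibitem[Kes59]{Kes} H.~Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. \textbf{92} (1959).

\bibitem[KH07]{KH} V.~Kaloshin and B.~Hunt, \emph{Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I}, Ann. of Math. \textbf{165} (2007).

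\bibitem[LPS86]{LPS} A.~Lubotzky, R.~Phillips and P.~Sarnak, \emph{Hecke operators and distributing points on the sphere I}, Comm. Pure Appl. Math. \textbf{39} (1986).

\bibitem[MdlS24]{MdlS} M.~Magee and M.~de la Salle, \emph{Strong asymptotic freeness of Haar unitaries in quasi-exponential dimensional representations}, preprint, 2024.

\bibitem[MM07]{MM} X.~Ma and G.~Marinescu, \emph{Holomorphic Morse inequalities and Bergman kernels}, Progress in Mathematics 254, Birkh\"auser, 2007.

\bibitem[MOP20]{MOP} S.~Mohanty, R.~O'Donnell and P.~Paredes, \emph{Explicit near-Ramanujan graphs of every degree}, Proceedings of STOC, 2020.

\bibitem[Non03]{Non} S.~Nonnenmacher, \emph{Spectral properties of noisy classical and quantum propagators}, Nonlinearity \textbf{16} (2003).

\bibitem[OW20]{OW} R.~O'Donnell and X.~Wu, \emph{Explicit near-fully X-Ramanujan graphs}, Proceedings of FOCS, 2020.

\bibitem[PS26]{PS} O.~Pikhurko and K.~Sakamoto, \emph{A zero-one law for the spectral gap property of pairs in $\SU(2)$}, arXiv:2603.17869.

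\bibitem[Sta83]{Sta} J.~Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983).

\bibitem[Tro15]{Tro} J.~Tropp, \emph{An introduction to matrix concentration inequalities}, Found. Trends Mach. Learn. \textbf{8} (2015).

\bibitem[vH25]{vH} R.~van Handel, \emph{The strong convergence phenomenon}, arXiv:2507.00346.

\end{thebibliography}

\end{document}
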